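# On resonance distributions of large random covers of Schottky surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting distribution of the resonances of a uniformly random cover of a Schottky surface near the line $\operatorname{Re}s=\delta/2$, where $\delta$ is the dimension of the limit set. It was known that no new resonances appear at a fixed distance to the right of this line. We show that on its left, in strips of width $n^{-\kappa}$, the resonances of a cover of degree $n$ equidistribute with an explicit density. The mass of this density up to height $T$ is at least $cT^{1+\delta}$, the order predicted by the fractal Weyl law. The main step is a polynomial lower bound for the least singular value of $I-L$, where $L$ is the transfer operator twisted by random permutations.

## 1. Introduction

Let $X=\Gamma\backslash\mathbb H^2$ be a non-elementary Schottky surface, and let $\delta\in(0,1)$ be the dimension of its limit set $\Lambda$. The number of resonances of $X$ with $\operatorname{Re}s>\sigma$ and $|\operatorname{Im}s|\le T$ is $O(T^{1+\delta})$ [Z, GLZ]. The fractal Weyl conjecture [LSZ] asserts that this order is attained in wide enough strips. The upper bound has been improved for $\sigma>\delta/2$ [N2, D, C, S], and Jakobson and Naud [JN] singled out $\operatorname{Re}s=\delta/2$ as the expected edge of the resonance set. Lower bounds are much weaker: the one given by the trace formula [GZ] is less than linear in $T$.

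In this paper we study the resonances of random covers, in the model of Magee and Naud [MN]. The group $\Gamma$ is free. Let $\phi:\Gamma\to S_n$ be a uniformly random homomorphism and $X_n$ the associated cover of degree $n$. Calderón, Magee and Naud [CMN] proved that, with probability tending to one, $X_n$ has no new resonances in a given compact subset of $\{\operatorname{Re}s>\delta/2\}$. Upper bounds proportional to the degree are in [PS]. To our knowledge, no asymptotic density of non-real resonances has been obtained for this model.

We find this density at the edge. The group $\Gamma$ is defined by discs $D_a$ that cover $\Lambda$. Let $\mu$ be the Patterson–Sullivan measure and $\mathcal P$ the pressure function. For $\xi,\zeta\in\Lambda$, set $k(\xi,\zeta)=|\xi-\zeta|^{-\delta-2it}$ if $\xi,\zeta$ lie in different discs, written $\xi\not\sim\zeta$, and $k(\xi,\zeta)=0$ otherwise. Let $j(\xi,\xi')$ be the length of the common initial part of the codings of $\xi$ and $\xi'$. With all integrals taken against $\mu$, define

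$$A=-\mathcal P'(\delta)\iint|k|^2,\qquad B(t)=\lim_{z\uparrow1}B_z(t),\qquad \rho(t)=\frac{A^2}{\pi B(t)},$$

$$B_z(t)=\iint_{\zeta\not\sim\zeta'}\Big|\int_\xi k(\xi,\zeta)\overline{k(\xi,\zeta')}\Big|^2+2\operatorname{Re}\iint_{\xi\sim\xi'}\frac{z^{j(\xi,\xi')}}{|\xi-\xi'|^{\delta-2it}}\iint_{\zeta,\zeta'}k(\xi,\zeta)\overline{k(\zeta,\zeta')}k(\zeta',\xi').\tag{1.1}$$

Let $\varepsilon=n^{-\kappa}$ with $0<\kappa<1/16$. Theorem 5.1 shows that, in probability,

$$\frac1{n\varepsilon}\#\{\text{resonances of }X_n:\ |\operatorname{Re}s-\delta/2|\le\varepsilon,\ \operatorname{Im}s\in\mathcal I\}\longrightarrow\int_{\mathcal I}\rho(t)\,dt$$

for every compact interval $\mathcal I$ that avoids a closed countable set. Theorem 5.2 shows that the harmonic mean of $\rho$ on $[1,T]$ has exact order $T^\delta$. Hence $X_n$ has at least $cn\varepsilon T^{1+\delta}$ resonances in the strip up to height $T$. These results hold for every $X$. They do not settle the fractal Weyl conjecture for a fixed surface: the degree tends to infinity before $T$ does, and the strip shrinks with $n$.

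We follow Girko's Hermitization [G], so the main task is a least singular value bound. For polynomials in random matrices with densities, such bounds are in [Han, CKMYZ]. He and Huang [HH] treated regular digraphs of fixed degree by combining switchings with reduction modulo primes. In their setting the matrix has integer entries and a switching has rank one. Here the coefficients are operators with no arithmetic structure, and a switching has infinite rank.

We also use switchings, but we exploit the low density of small singular values near the edge. It forces the local blocks of the resolvent to carry almost no information about the state of a switch. Their law is then nearly invariant under a unipotent flow, and this makes them small at every scale. We also use the polynomial method of [CGTV], Maurey's empirical method [Pi], and a cubic equation at the edge in the manner of [AEK].

Section 2 contains preliminaries. Section 3 treats the limiting operator. Section 4 proves the least singular value bound, and Section 5 deduces the distribution of resonances. Two lemmas on random permutations are proved in the appendices.

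We use the following notation.

- We write $s=\sigma+it$, $h=\sigma-\delta/2$, $h_-=\max(-h,0)$ and $\eta_0=n^{-1/8}$.
- The operator, Hilbert–Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$. Inner products are linear in the first variable.
- Constants $c,C>0$ may depend on $X$ and on the compact set in which $s$ varies. The degree $n$ is always large.

## 2. Preliminaries

### 2.1. Transfer operators

Let $a$ range over $2d$ letters with an involution $a\mapsto\bar a$. The discs $D_a$ are centred on $\mathbb R$ and have disjoint closures. The generator $\gamma_a=\gamma_{\bar a}^{-1}$ maps the exterior of $D_{\bar a}$ onto $D_a$. Put $\Lambda_a=\Lambda\cap D_a$. On the Bergman space $\mathcal H$ of $\bigcup_aD_a$, define

$$K_af(z)=\gamma_a'(z)^sf(\gamma_az)\quad(z\notin D_{\bar a}),\qquad K_af=0\text{ on }D_{\bar a}.$$

Then $K_{\bar a}K_a=0$. For $w=a_1\cdots a_k$, the operator $K_w=K_{a_1}\cdots K_{a_k}$ vanishes unless $w$ is reduced. In that case it is the weighted composition with $\gamma_w=\gamma_{a_k}\cdots\gamma_{a_1}$.

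Write $xa=\phi(\gamma_a)x$ for $x\in[n]$. The edges from $x$ to $xa$ form the Schreier graph. On $\mathcal H\otimes\mathbb C^n$ put

$$(Lf)_x=\sum_aK_af_{xa},\qquad M=I-L,\qquad Z_n(s)=\det M.$$

Let $\mathcal L_s=\sum_aK_a$ and $Z(s)=\det(I-\mathcal L_s)$. The following facts are standard; see [B, BD, MN, N1].

**Lemma 2.1.**

1. The zeros of $Z_n$ in $\{\sigma>0\}$ are the resonances of $X_n$, with multiplicity. The only zero of $Z$ in $\{\sigma\ge\delta\}$ is $\delta$.
2. For reduced $w$ there are numbers $e^{-C|w|}\le\lambda_w\le Ce^{-c|w|}$ with $\|K_w\|\le C\lambda_w^\sigma$ and $\sum_{|w|=k}\lambda_w^\delta\le C$.
3. If $\Pi_r$ projects onto polynomials of degree less than $r$ on each disc, then $\|K_a-\Pi_rK_a\Pi_r\|_1\le Ce^{-cr}$.
4. If $w$ is cyclically reduced and $\ell_w$ is the translation length of $\gamma_w$, then $\operatorname{tr}K_w=e^{-s\ell_w}/(1-e^{-\ell_w})$. Otherwise $\operatorname{tr}K_w=0$.
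5. The spectral radius of $\mathcal L_s$ is at most $e^{\mathcal P(\sigma)}$, which is an algebraically simple eigenvalue of $\mathcal L_\sigma$. Moreover $\mathcal P(\delta)=0$ and $\mathcal P'<0$.
6. We have $\int f\,d\mu=\int(f\circ\gamma)|\gamma'|^\delta d\mu$ for $\gamma\in\Gamma$, and $\mu([\xi-r,\xi+r])\asymp r^\delta$ for $\xi\in\Lambda$, $r\le1$.

### 2.2. Time reversal

For $\xi\in D_b$, let $e_\xi(z)=((z-\xi)^2)^{-s}$ on the other discs and $e_\xi=0$ on $D_b$. Let $\mathrm{ev}_\xi$ denote evaluation at $\xi$. The identity $(\gamma z-\gamma\xi)^2=\gamma'(z)\gamma'(\xi)(z-\xi)^2$ gives, for $\xi\notin D_a$,

$$K_ae_\xi=\gamma_{\bar a}'(\xi)^se_{\gamma_{\bar a}\xi},\qquad \mathrm{ev}_\xi K_{\bar a}=\gamma_{\bar a}'(\xi)^s\,\mathrm{ev}_{\gamma_{\bar a}\xi}.\tag{2.1}$$

Both left sides vanish for $\xi\in D_a$. Define a bounded antilinear map on $\mathcal H$ by $Ju(\xi)=\langle e_\xi,u\rangle$.

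**Lemma 2.2.** We have $\langle Ju,u'\rangle=\langle Ju',u\rangle$ and $K_aJ=JK_{\bar a}^*$, so that $MJ=JM^*$. If $t\ne0$ and $u,u'\ne0$, then $\langle K_wJu',u\rangle\neq0$ for some $w$ with $|w|\ge2$.

*Proof.* The identities follow from the symmetry of the kernel and from (2.1).

On $D_a$ we have $Ju=\sum_{b\ne a}f_b$, where $f_b$ is the contribution of $u|_{D_b}$. Continuation along a loop that winds once around $D_b$ alone multiplies $f_b$ by $e^{-4\pi is}\ne1$ and fixes the other terms. Thus $Ju=0$ forces every $f_b=0$. Expanding $f_b$ at infinity shows that $u|_{D_b}$ is then orthogonal to all polynomials. So $J$ is injective.

Each $\Lambda_a$ has accumulation points in $D_a$, so there are $\xi_\pm\in\Lambda$ with $Ju(\xi_-)Ju'(\xi_+)\neq0$. Take long words with $\gamma_w^{\pm1}\infty\to\xi_\pm$. Since $\gamma_w'(z)=c_w^{-2}(z-\gamma_w^{-1}\infty)^{-2}$ with $c_w$ real,

$$|c_w|^{2s}\langle K_wJu',u\rangle\to Ju'(\xi_+)Ju(\xi_-).\qquad\square$$

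### 2.3. The function $B$

Define three compact maps on the trace class of $\mathcal H$:

$$\mathcal T_PY=\sum_aK_aYK_a^*,\qquad\mathcal T_QY=\sum_aK_a^*YK_a,\qquad\mathcal T_RY=\sum_aK_aYK_{\bar a}.$$

For a family $(Y_a)$, write $Y=\sum_aY_a$ and $Y^{(a)}=Y-Y_{\bar a}$. In this subsection $s=\delta/2+it$ with $t\ne0$. Put

$$P^0_a=\int_{\Lambda_{\bar a}}e_\xi e_\xi^*\,d\mu,\qquad Q_a^0=\int_{\Lambda_{\bar a}}\mathrm{ev}_\xi^*\,\mathrm{ev}_\xi\,d\mu.$$

By (2.1) and the conformality of $\mu$, we have $P_a^0=K_aP^0K_a^*$ and $Q_a^0=K_{\bar a}^*Q^0K_{\bar a}$.

**Lemma 2.3.** The eigenvalue $1$ of $\mathcal T_P$ and of $\mathcal T_Q$ is algebraically simple, $1-\mathcal T_R$ is invertible, and

$$\operatorname{tr}\big(Q^0(\partial_\sigma\mathcal T_P)P^0\big)=-2A.\tag{2.2}$$

The limit $B_z\to B$ is locally uniform on $\mathbb R\setminus\{0\}$, and $B$ is even and real analytic there. If $(R_a^0)$ solves $R_a^0=K_a(R^0-P^{0(a)}Q^{0(a)})K_{\bar a}$, then

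$$B(t)=\sum_a\operatorname{tr}Q^0_{\bar a}\Big[P^{0(a)}Q^{0(a)}P^{0(a)}-R^{0(a)}P^{0(a)}-P^{0(a)}(R^{0(a)})^*\Big].\tag{2.3}$$

*Proof.* On Hilbert–Schmidt operators the three maps are of trace class, with the same non-zero spectrum and multiplicities. By Lemma 2.1(4),

$$\operatorname{tr}\mathcal T_P^k=\operatorname{tr}\mathcal T_Q^k=\sum_{|w|=k}|\operatorname{tr}K_w|^2=\sum_{j\ge0}\operatorname{tr}\mathcal L_{2\sigma+j}^k,\qquad\operatorname{tr}\mathcal T_R^k=\sum_{j\ge0}\operatorname{tr}\mathcal L_{2s+j}^k.$$

So their Fredholm determinants are products of those of $\mathcal L_{2\sigma+j}$, respectively $\mathcal L_{2s+j}$. The spectral claims follow from Lemma 2.1(1) and (5), and $\mathcal T_R$ has spectral radius at most $1$. The leading eigenvalue of $\mathcal T_P$ is $e^{\mathcal P(2\sigma)}$ and $\operatorname{tr}P^0Q^0=\iint|k|^2$. This gives (2.2).

For $z<1$, solve $R_a^z=zK_a(R^z-P^{0(a)}Q^{0(a)})K_{\bar a}$ by iteration. By (2.1) and conformality, the $j$-th term is an integral over the pairs with $j(\xi,\xi')=j$, and

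$$R_a^z=-\iint_{\Lambda_{\bar a}\times\Lambda_{\bar a}}z^{j(\xi,\xi')}|\xi-\xi'|^{-\delta+2it}\,e_\xi\,\mathrm{ev}_{\xi'}\,d\mu\,d\mu.$$

Since $\mathrm{ev}_\zeta e_\xi=k(\xi,\zeta)$, the right side of (2.3) with $R^z$ in place of $R^0$ equals (1.1). The remaining claims follow from the invertibility of $1-\mathcal T_R$. $\square$

## 3. The limiting operator

The Hermitization $\mathbf H=\begin{pmatrix}0&M\\M^*&0\end{pmatrix}$ is a nearest-neighbour operator with fibre $\mathcal H\oplus\mathcal H$. Its on-site term is $\mathbf e=\begin{pmatrix}0&I\\I&0\end{pmatrix}$. Its hopping terms are $\mathbf k_a=-\mathbf d_a\mathbf e=\mathbf k_{\bar a}^*$, where $\mathbf d_a=\operatorname{diag}(K_a,K_{\bar a}^*)$. Put

$$G(\eta)=(\mathbf H-i\eta)^{-1},\qquad F_\eta(s)=\tfrac12\operatorname{tr}\log\frac{M^*M+\eta^2}{1+\eta^2}.$$

The same operators on the Cayley tree of $\Gamma$, with root $o$, carry the index $\infty$. Define $\Phi_\eta$ as $F_\eta$, with $M_\infty$ in place of $M$ and the trace taken over the block $(o,o)$. Let $m=\partial_\eta\Phi_\eta$ and $\Phi=\lim_{\eta\downarrow0}\Phi_\eta$.

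Haagerup's inequality [Haa] bounds convolution by a function on the sphere of radius $k$ by $k+1$ times its $\ell^2$ norm. Applied to $w\mapsto\|K_w\|$, it shows that $\|L_\infty^k\|$ decays exponentially when $h>0$. The block $(o,o)$ of $L_\infty^k$ vanishes for $k\geq1$. Hence

$$\Phi=0,\qquad\Phi_\eta=O(\eta^2)\qquad\text{locally uniformly in }\{h>0\}.\tag{3.1}$$

Let $g_a$ be the root block of the resolvent of the branch beyond the edge from $o$ to $oa$, and let $\Sigma_a=\mathbf k_ag_a\mathbf k_{\bar a}$. Schur's formula gives

$$g_a=(\mathbf e-i\eta-\Sigma^{(a)})^{-1},\qquad G^\infty_{o,o}=(\mathbf e-i\eta-\Sigma)^{-1},\qquad G^\infty_{oa,o}=-g_a\mathbf k_{\bar a}G^\infty_{o,o}.\tag{3.2}$$

**Lemma 3.1.** We have $B\ge0$ on $\mathbb R\setminus\{0\}$. Let $\mathcal I\subset\mathbb R\setminus\{0\}$ be a compact interval on which $B>0$. Uniformly for $t\in\mathcal I$ and small $|h|,\eta$,

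$$\sum_a\|\Sigma_a\|_1\asymp m\le C(|h|^{1/2}+\eta^{1/3}),\qquad\Phi(s)=\pi\rho(t)h_-^2\big(1+O(|h|^{1/2})\big).$$

*Proof.* **Step 1: the cubic equation.** The block form of $\mathbf H$ gives $\Sigma_a=\begin{pmatrix}iP_a&R_a\\R_a^*&iQ_a\end{pmatrix}$ with $P_a,Q_a\ge0$. In this step we assume only that $t\neq0$ and that $\nu=\sum_a\|\Sigma_a\|_1$, $\eta$ and $|h|$ are at most a small constant $r_0$. Since $\mathbf d_a\mathbf e\mathbf d_a^*=0$, (3.2) reads

$$\Sigma_a=\mathbf d_a(S+S\mathbf eS+S\mathbf eS\mathbf eS+\cdots)\mathbf d_a^*,\qquad S=i\eta+\Sigma^{(a)}.$$

Since $\mathbf d_a\mathbf d_{\bar a}=0$, we may replace $\Sigma^{(a)}$ by $\Sigma$ in the linear term.

The trace of the $(1,1)$ block gives $\eta\le C\nu$. The $(1,2)$ block and the invertibility of $1-\mathcal T_R$ give $\|R_a\|_1\le C\nu^2$. By cyclicity of the trace, $\Phi_\eta$ is unchanged if $M^*M$ is replaced by $MM^*$. So the two diagonal blocks of $G^\infty_{o,o}$ give

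$$m=\operatorname{tr}P+O(\nu^2)=\operatorname{tr}Q+O(\nu^2).$$

Therefore $m\asymp\nu$. With errors in trace norm, we now have

$$R_a=K_a\big[R-P^{(a)}Q^{(a)}\big]K_{\bar a}+O(\eta m+m^3),$$

$$P_a=K_a\big[P+\eta+R^{(a)}P^{(a)}+P^{(a)}R^{(a)*}-P^{(a)}Q^{(a)}P^{(a)}\big]K_a^*+O(\eta m^2+m^4),\tag{3.3}$$

and a similar equation for $Q_a$.

Sum (3.3) over $a$ and take the trace against $Q^0$. This first gives $\eta\le C(|h|m+m^3)$. Put $\Delta=|h|+m$, $p=m/\operatorname{tr}P^0$ and $q=m/\operatorname{tr}Q^0$. Lemma 2.3 then yields

$$P_a=pP_a^0+O(m\Delta),\qquad Q_a=qQ_a^0+O(m\Delta),\qquad R_a=pqR_a^0+O(m^2\Delta).$$

Insert these in the same trace identity and use (2.2) and (2.3). With $\Upsilon=\operatorname{tr}P^0\operatorname{tr}Q^0$, we obtain

$$\eta=\frac{2A}{\Upsilon}hm+\frac{B(t)}{\Upsilon^2}m^3+O\big(\Delta(|h|m+m^3)\big).\tag{3.4}$$

**Step 2: continuity.** The powers of the restriction of $L_\infty$ to a branch are restrictions of the powers of $L_\infty$. So for $h>0$ the restriction of $M_\infty$ is invertible, and the root block of its inverse is $I$. Hence $g_a\to\mathbf e$ and $\nu\to0$ as $\eta\downarrow0$.

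Suppose $B(t)<0$, and fix $h>0$ much smaller than $r_0^2$. By (3.4), $\nu\le r_0$ implies $\nu\le C\sqrt h$ and $\eta\le Ch^{3/2}$. By continuity in $\eta$, these bounds hold up to $\eta=r_0$, a contradiction. Thus $B\ge0$.

If $B>0$ on $\mathcal I$, then $\nu\le r_0$ implies $\nu\le C(|h|^{1/2}+\eta^{1/3})$. Continuity in $(h,\eta)$ proves the first estimate.

**Step 3: the potential.** By (3.2),

$$\partial_\sigma\Phi_\eta=-\tfrac12\operatorname{Re}\sum_a\operatorname{tr}\big((\partial_\sigma\mathbf k_a)g_a\mathbf k_{\bar a}G^\infty_{o,o}\big).$$

Expand both resolvents around $\mathbf e$. A term in which either one is replaced by $\mathbf e$ vanishes, because $K_{\bar a}\,\partial_\sigma K_a=(\partial_\sigma K_a)K_{\bar a}=0$. What remains is

$$\partial_\sigma\Phi_\eta=\tfrac12\operatorname{tr}\big(Q(\partial_\sigma\mathcal T_P)P\big)+O(m^2\Delta)=-\frac{Am^2}{\Upsilon}\big(1+O(\Delta)\big).$$

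For $h<0$, (3.4) and $\eta>0$ force $m^2\ge c|h|$. So every limit point of $m^2/\Upsilon$ as $\eta\downarrow0$ is $(2A|h|/B)(1+O(|h|^{1/2}))$. Integrating in $\sigma$ and using (3.1) completes the proof. $\square$

The next lemma is proved in Appendix A.

**Lemma 3.2.** Let $\eta=\eta_0$ and let $s$ range over a compact set.

1. With probability at least $1-e^{-n^{1/3}}$, we have $|F_{\eta_0}(s)-n\Phi_{\eta_0}(s)|\le Cn\eta_0$ for all $s$.
2. $\frac1n\mathbb E\operatorname{Im}\operatorname{tr}\big(G-(\mathbf e-i\eta_0)^{-1}\big)=2m+O(\eta_0)$.
3. For a fixed word $w$, $\mathbb E\|\mathbf k_a(G_{x,xw}-G^\infty_{o,ow})\mathbf k_{a'}\|_2^2\le C\eta_0$.

## 4. Least singular value estimation

Let $\mathcal E=\{0\}\cup\{t:B(t)=0\}\cup\{t:Z(\delta/2+it)=0\}$.

**Theorem 4.1.** Let $\mathcal I\subset\mathbb R\setminus\mathcal E$ be a compact interval and $\kappa>0$. There is $c>0$ such that, for each $s$ with $|h|\le n^{-\kappa}$ and $t\in\mathcal I$, with probability at least $1-n^{-c}$,

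$$\|M^{-1}\|\le2n\qquad\text{and}\qquad\big|\log|Z_n(s)|-n\Phi(s)\big|\le Cn^{7/8}.$$

*Outline of the proof.* We bound the number of singular values below $\eta$, for dyadic $\eta$ from $\eta_0$ down to $1/n$. Section 4.1 introduces small cells of the graph that can be switched, and a resolvent block $\Theta$ for each cell. Section 4.2 shows that $\Theta$ is nearly independent of the state of its cell. Section 4.3 deduces that the switchings act almost trivially on the small singular vectors. Section 4.4 shows that they act non-trivially on every approximate null vector. Section 4.5 compares the two statements.

Set

$$\theta=n^{-\min(\kappa/2,\,1/24)},\qquad U=\theta^{-1/1000}.$$

In this section $\lesssim$ hides constants and powers of $\log n$. Except in Section 4.4, we replace $K_a$ by $\Pi_rK_a\Pi_r$ acting on $\Pi_r\mathcal H$, with $r\asymp\log n$ so large that $L$ changes by at most $n^{-10}$ in trace norm. The relation $K_{\bar a}K_a=0$ is preserved. Lemmas 3.1 and 3.2 give

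$$\mathbb E\operatorname{Im}\operatorname{tr}G(\eta_0)=\eta_0\,\mathbb E\|G(\eta_0)\|_2^2\lesssim n\theta.\tag{4.1}$$

Let $N(\eta)$ be the number of singular values of $M$ in $[0,\eta]$. Fix $\eta\in[1/n,\eta_0]$ and put

$$\Xi=\sup_{\eta\le\eta'\le\eta_0}\frac{N(\eta')}{n\eta'},\qquad\chi=\varphi(\Xi/U^{18}),$$

where $\varphi$ equals $1$ on $[0,1]$, vanishes on $[2,\infty)$ and is linear in between.

### 4.1. Cells

Fix a reduced word $w=a_1\cdots a_k$ with $k\ge2$. Constants may depend on $w$, but exponents do not. The *cell* with roots $p_1,y_1,y_2$ consists of the path $p_0,\dots,p_k$, where $p_j=p_{j-1}a_j$, the edge from $y_1$ to $q_1=y_1\bar a_1$, and the edge from $y_2$ to $q_2=y_2a_k$.

Take $b=\lfloor n\eta_0\rfloor$ cells $W_1,\dots,W_b$ with fixed distinct roots. A cell is *valid* if its $k+5$ vertices are distinct, span no other edges, and are neither equal nor adjacent to vertices of other cells. A given cell is invalid with probability $O(\eta_0)$. The law of $\phi$ is invariant under relabelling, so in expectations we may take the roots to be uniformly random distinct vertices.

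A valid cell has two switchings. One exchanges the $\bar a_1$-images of $p_1$ and $y_1$. The other exchanges the $a_k$-images of $p_{k-1}$ and $y_2$. They preserve every vertex set $W_i$ and the set of valid cells.

Order the pairs $\{p_0,q_1\}$ and $\{p_k,q_2\}$ by their labels in $[n]$. Then each valid cell has a state $c_i\in\{0,1\}^2$. Given the orbit of $\phi$ under all switchings, the states are independent and uniform.

The restriction of $\mathbf H$ to a valid cell in state $c$ is a deterministic matrix $\mathbf h_c$. Its inverse is bounded, because $L$ is nilpotent on a finite forest. Let $E_i$ be the block of $\mathbf H$ that maps $W_i$ to its complement. It is constant along the orbit. Define

$$\Theta_i=\Theta_i(\eta)=E_i^*G(\eta)E_i.$$

This is a matrix of size $O(r)$ with $\operatorname{Im}\Theta_i\ge0$.

For two states $c,c'$, put $\mathbf X=(\mathbf h_c-i\eta)^{-1}-(\mathbf h_{c'}-i\eta)^{-1}$ and

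$$\Theta^{[\tau]}=(I+\tau\Theta\mathbf X)^{-1}\Theta.$$

Suppose the state of cell $i$ changes from $c$ to $c'$. Schur's formula and the resolvent identity show that the new block satisfies $\Theta_i'=\Theta_i-\Theta_i\mathbf X\Theta_i'$. Consequently $(I+\Theta_i\mathbf X)(I-\Theta_i'\mathbf X)=I$, and

$$(\Theta_i')^{[j]}=\Theta_i^{[j+1]},\tag{4.2}$$

where either side is defined exactly when the other is.

We also have

$$\mathbb E\big[1_{\{i\text{ valid}\}}\|\Theta_i(\eta_0)\|_2^2\big]\lesssim\theta.\tag{4.3}$$

Indeed, entries that involve two different roots have mean square $\lesssim n^{-2}\mathbb E\|G(\eta_0)\|_2^2\lesssim\theta/b$. By Lemma 3.2(3), entries that involve one root may be replaced by their values on the tree. There the block is $(I-S_0(\mathbf h-i\eta_0)^{-1})^{-1}S_0$, where $\mathbf h$ is the relevant component of $\mathbf h_c$ and $S_0$ is block diagonal with sums of the $\Sigma_a$ as blocks. This is $O(\theta)$ by Lemma 3.1.

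### 4.2. The resolvent does not reveal the states

**Lemma 4.1.** Let $f$ be a $[0,1]$-valued function of matrices with Lipschitz constant at most $U^{28}$. For every state $c$,

$$\mathbb E\Big[\chi\,\Big|\frac1b\sum_{i\text{ valid}}\big(1_{\{c_i=c\}}-\tfrac14\big)f(\Theta_i)\Big|\Big]\lesssim U^{-70}.$$

*Proof.* Let $E=(E_i)_{i\text{ valid}}$. Let $(\lambda_j,\psi_j)$ be orthonormal eigenpairs of $\mathbf H$, and let $z_j=E^*\psi_j$, with components $z_j(i)$. Then

$$\Theta_i=\Theta_i(\eta_0)+\sum_j\varpi_jz_j(i)z_j(i)^*,\qquad\varpi_j=\frac1{\lambda_j-i\eta}-\frac1{\lambda_j-i\eta_0}.$$

For $|\lambda_j|>\eta_0$ we have $|\varpi_j|\le2\eta_0/(\lambda_j^2+\eta_0^2)$. These terms therefore contribute at most $2\operatorname{tr}\operatorname{Im}\Theta_i(\eta_0)$ in norm. By (4.3), they and $\Theta_i(\eta_0)$ can be dropped with mean error $\lesssim\sqrt\theta$. From now on $|\lambda_j|\le\eta_0$.

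Dyadic summation gives $\sum_j|\varpi_j|\lesssim n\Xi$. Averaging over the roots, we get

$$V:=\frac1b\sum_j|\varpi_j|\Big(\frac bn+\|z_j\|^2\Big),\qquad\mathbb E[\chi V]\lesssim U^{18}.\tag{4.4}$$

**Step (a): the $z_j$ lie near a small subspace that does not depend on the states.** Choose a second, independent uniform point of the orbit, and mark its objects with $\circ$. Put $G^\circ=G^\circ(\eta_0)$ and

$$Y=\frac{n\eta_0^2}{b^2}\|E^*G^\circ\|_2^2+\frac1b\|E^*G^\circ E\|_2^2.$$

The second point is itself a uniform homomorphism. By (4.1), (4.3) and averaging over the roots, $\mathbb EY\lesssim\theta$. At a cost $\lesssim\theta^{1/4}$, we assume $Y\le\theta^{3/4}$. Let $\mathcal S$ be spanned by the top $\lceil\sqrt\theta\,b\rceil$ left singular vectors of each of the two matrices in $Y$. It depends only on the orbit and the second point.

On a valid cell, $\psi_j=-(\mathbf h_{c_i}-\lambda_j)^{-1}z_j(i)$. Define $\psi_j^\circ$ by using $c_i^\circ$ in this formula and leaving $\psi_j$ unchanged elsewhere. Then $\|\psi_j^\circ\|\le C$, $E^*\psi_j^\circ=z_j$, and $(\mathbf H^\circ-\lambda_j)\psi_j^\circ=Ez_j'$ with $\|z_j'\|\le C\|z_j\|$. Hence

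$$z_j=(\lambda_j-i\eta_0)E^*G^\circ\psi_j^\circ+E^*G^\circ Ez_j'.$$

The $l$-th singular value of a matrix is at most $l^{-1/2}$ times its Hilbert–Schmidt norm. So the projection $\tilde z_j$ of $z_j$ on $\mathcal S$ satisfies

$$\|z_j-\tilde z_j\|\le C\theta^{1/8}\big(\sqrt{b/n}+\|z_j\|\big).$$

Replacing $z_j$ by $\tilde z_j$ changes the array $(\Theta_i)$ by $O(\theta^{1/8}V)$ in the norm $b^{-1}\sum_i\|\cdot\|$.

**Step (b): sparsification.** With independent signs $g_j$, put

$$x=\sum_jg_j|\varpi_j|^{1/2}e^{i\arg\varpi_j}\tilde z_j,\qquad y=\sum_jg_j|\varpi_j|^{1/2}\tilde z_j.$$

The mean of $x(i)y(i)^*$ is $\sum_j\varpi_j\tilde z_j(i)\tilde z_j(i)^*$. Its root mean square Hilbert–Schmidt norm is at most $C\sum_j|\varpi_j|\|\tilde z_j(i)\|^2$. Average $l=\lceil\theta^{-1/4}\rceil$ independent copies. For some outcome, the resulting array is within $C\theta^{1/8}V$ of its mean.

That array is determined by $2l$ vectors of $\mathcal S$ of norm at most $n^C$. Rounding them to a polynomially fine net changes it by at most $1/n$. This leaves a set $\mathcal N$ of possible arrays that depends only on $\mathcal S$, with $\log|\mathcal N|\lesssim\theta^{1/4}b$.

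**Step (c).** Given the orbit and the second point, the states are independent and uniform. Hoeffding's inequality gives

$$\mathbb E\max_{(\tilde\Theta_i)\in\mathcal N}\Big|\frac1b\sum_{i\text{ valid}}\big(1_{\{c_i=c\}}-\tfrac14\big)f(\tilde\Theta_i)\Big|\lesssim\theta^{1/8}.$$

With (4.4), the total is $\lesssim\theta^{1/8}U^{28}U^{18}=U^{-79}$. $\square$

### 4.3. Invariance under the flow

Let $i$ be uniform in $[b]$, and write $\Theta=\Theta_i$ and $S=(\operatorname{Im}\Theta)^{1/2}$. Put

$$\mathbf D=\mathbf h_{11}^{-1}-\mathbf h_{10}^{-1}-\mathbf h_{01}^{-1}+\mathbf h_{00}^{-1}.$$

**Lemma 4.2.** $\mathbb P\big(\Xi\le1,\ i\text{ valid},\ \|S\mathbf DS\|>U^{-1/3}\big)\lesssim U^{-1}$.

*Proof.* Fix two states $c,c'$ and the corresponding $\mathbf X$. Let

$$f_j(\Theta)=\varphi(\|\Theta^{[j]}\|/U)\,\min\big(1,\|\Theta^{[j]}\mathbf X\Theta^{[j]}\|\big),$$

with $f_j=0$ where $\Theta^{[j]}$ is undefined. Since $(I+j\Theta\mathbf X)^{-1}=I-\Theta^{[j]}j\mathbf X$, the function $f_j$ vanishes near such points. The differential of $\Theta^{[j]}$ is

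$$(I-j\Theta^{[j]}\mathbf X)\,d\Theta\,(I-j\mathbf X\Theta^{[j]}).$$

So $f_j$ is $CU^{27}$-Lipschitz for $j\le U^{12}$.

All expectations below are restricted to valid $i$. A switching has rank $O(r)$ and $n\eta\ge1$. It therefore changes $\Xi$ by $O(r)$ and $\chi$ by $\lesssim U^{-18}$. By (4.2) and Lemma 4.1, up to errors $\lesssim U^{-18}$,

$$\tfrac14\mathbb E[\chi f_{j+1}]\approx\mathbb E[\chi1_{\{c_i=c\}}f_{j+1}]\approx\mathbb E[\chi1_{\{c_i=c'\}}f_j]\approx\tfrac14\mathbb E[\chi f_j].$$

Thus $|\mathbb E\chi f_j-\mathbb E\chi f_0|\lesssim U^{-6}$ for $j\le U^{12}$.

Next fix $\Theta$ and note that $\partial_\tau\Theta^{[\tau]}=-\Theta^{[\tau]}\mathbf X\Theta^{[\tau]}$. If $f_j>U^{-5}$, then the real or imaginary part $g$ of some entry of $\Theta^{[\tau]}$ satisfies

$$|g|\le2U,\qquad|g'|\ge U^{-5}/(Cr)$$

at $\tau=j$. Each $g$ is a real rational function of degree $O(r)$. The two inequalities therefore define $O(r)$ intervals. On each of them $g$ is monotone, so each has length $O(rU^6)$. Hence $f_j>U^{-5}$ for $\lesssim U^6$ integers $j$. Averaging over $j\le U^{12}$ gives $\mathbb E\chi f_0\lesssim U^{-5}$.

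The argument leading to (4.4) gives $\mathbb E[1_{\{\Xi\le1\}}\|\Theta\|]\lesssim1$. So on $\{\Xi\le1\}$, outside an event of probability $\lesssim U^{-1}$,

$$\|\Theta\|\le U,\qquad\|\Theta\mathbf X\Theta\|\le U^{-4}\quad\text{for all }c,c'.$$

For any matrix $Y$ we have $\|SY\|^2\le\|Y\|\|\Theta Y\|$ and $\|YS\|^2\le\|Y\|\|Y\Theta\|$. Applying both,

$$\|S\mathbf XS\|^4\le\|S\mathbf X\|^2\|S\mathbf X\Theta\|^2\le C\|\Theta\|^2\|\Theta\mathbf X\Theta\|\le CU^{-2}.$$

Finally, $\mathbf D$ is a difference of two matrices $\mathbf X$, up to $O(\eta)$. $\square$

### 4.4. Approximate null vectors

Here the operators are not truncated. For $u\in\mathcal H\otimes\mathbb C^n$ define

$$\beta_w(u;x,y,y')=2\big\langle K_wJ(u_{xw}-u_{y'}),\,u_x-u_y\big\rangle.$$

Fix $0<\alpha<1/24$. Lemma B.1 provides an event $\mathcal G$, invariant under relabelling and of probability at least $1-n^{-\alpha/2}$. On it, the restriction $L_\Omega$ of $L$ to any vertex set $\Omega$ satisfies

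$$\|(I-L_\Omega)^{-1}\|\lesssim1\qquad\text{whenever }|\Omega|\le n^{1-\alpha}.\tag{4.5}$$

**Lemma 4.3.** There is a finite set $\mathcal W$ of reduced words of length at least $2$, independent of $n$ and $s$, with the following property. On $\mathcal G$, if $\|u\|=1$ and $\|M^*u\|\le2\eta_0$, then for some $w\in\mathcal W$ we have $|\beta_w(u;x,y,y')|\ge cn^{-1-2\alpha}$ for at least $cn^{3-4\alpha}$ triples.

*Proof.* Put $\tau=n^{-1/2-\alpha}$ and $d_{xy}=u_x-u_y$.

We first show that $\|d_{xy}\|\ge\tau$ for at least $n^{2-\alpha}$ pairs. Otherwise there are a vertex $y$ and a set $\Omega$ with $|\Omega|\le n^{1-\alpha}$ such that $\|u_x-u_y\|<\tau$ off $\Omega$. Choose a vertex at distance at least $2$ from $\Omega$ where $M^*u$ has norm at most $\tau$. The equation at that vertex gives $\|(I-\mathcal L_s^*)u_y\|\le C\tau$. Since $\mathcal I$ avoids $\mathcal E$, we get $\|u_y\|\le C\tau$. So the restriction of $u$ to $\Omega^c$ has norm $O(n^{-\alpha})$. Then $\|(I-L_\Omega)^*u|_\Omega\|=O(n^{-\alpha})$, contrary to (4.5).

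Call a pair *regular* if $\|d_{xy}\|\ge\tau$ and $\|d_{xa,ya}\|\le C_1\|d_{xy}\|$ for all $a$. From a pair with $\|d_{xy}\|\ge\tau$ that is not regular, move to a neighbour where the norm is more than $C_1$ times larger. This reaches a regular pair within $\log n/\log C_1$ steps. If $C_1=C_1(\alpha)$ is large, each regular pair is reached from at most $n^\alpha$ pairs. So there are at least $n^{2-2\alpha}$ regular pairs.

Discard the pairs that contain a vertex where $M^*u$ has norm greater than $n^{-\alpha}\tau$. There are $O(n^{7/4+4\alpha})=o(n^{2-2\alpha})$ of them. For each remaining pair, $d_{xy}/\|d_{xy}\|$ is within $2n^{-\alpha}$ of a vector $\sum_aK_a^*f_a$ with $\|f_a\|\le C_1$. These vectors lie in a fixed compact subset of $\mathcal H$.

By Lemma 2.2 and compactness, there is a finite set $\mathcal W$ such that any two remaining pairs $(y,\tilde y)$ and $(y',\tilde y')$ satisfy

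$$\max_{w\in\mathcal W}|\langle K_wJd_{y'\tilde y'},d_{y\tilde y}\rangle|\ge c\tau^2.$$

One word $w$ works for $cn^{4-4\alpha}$ quadruples. For every $x$, twice this inner product is the alternating sum of $\beta_w(u;x,\cdot,\cdot)$ over $\{y,\tilde y\}\times\{y',\tilde y'\}$. The lemma follows. $\square$

### 4.5. Proof of Theorem 4.1

Choose $\alpha$ so that $n^\alpha=U^{1/30}$. We show that, with probability at least $1-n^{-c}$,

$$N(\eta)\le n\eta/2\qquad\text{for all }\eta=2^{-j}\eta_0\ge1/n.\tag{4.6}$$

By (4.1), this fails at $\eta_0$ with probability $\lesssim\theta$. For $\eta<\eta_0$, let $\mathcal B$ be the event that $\mathcal G$ holds and $\eta$ is the largest scale at which (4.6) fails. On $\mathcal B$ we have $\Xi\le1$ and $n\eta/2<N(\eta)\le n\eta$.

Let $u=\sum_jg_ju_j$, where the $u_j$ are orthonormal left singular vectors of $M$ with singular values at most $\eta$, and the $g_j$ are independent signs. Then $\|u\|^2=N(\eta)$. Write $\beta_w=\beta_w(u;p_0,q_1,q_2)$ for a random cell built from $w$. Lemma 4.3 gives

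$$\sum_{w\in\mathcal W}\mathbb P\big(\mathcal B,\ |\beta_w|\ge cn^{-2\alpha}\eta\big)\ge cn^{-4\alpha}\,\mathbb P(\mathcal B).\tag{4.7}$$

For an upper bound, put $v=\Pi_rJu$, $\mathbf u=(u,0)$ and $\mathbf v=(0,v)$. On a valid cell $W$, each block of $M_W^{-1}$ is the product of the $K_a$ along the corresponding path. Only paths through both switched edges survive in the mixed difference $\mathbf D$. They join $\{p_0,q_1\}$ to $\{p_k,q_2\}$ and carry $K_w$ or $K_{w^{-1}}$. Using $K_{\bar a}K_a=0$, we find

$$\pm\langle\mathbf D\mathbf h_{c_i}\mathbf v|_W,\mathbf h_{c_i}\mathbf u|_W\rangle=\langle K_w(v_{p_k}-v_{q_2}),u_{p_0}-u_{q_1}\rangle+\langle K_{w^{-1}}(v_{p_0}-v_{q_1}),u_{p_k}-u_{q_2}\rangle.$$

By Lemma 2.2, each term on the right equals $\beta_w/2+O(n^{-8})$.

Next, $E_i^*\mathbf u=(\mathbf H\mathbf u)|_W-\mathbf h_{c_i}\mathbf u|_W$, and likewise for $\mathbf v$. Since $MJ=JM^*$, both $\mathbf H\mathbf u$ and $\mathbf H\mathbf v$ have norm $O(\eta\|u\|)$. Averaging over the roots, we see that on $\mathcal B$

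$$\beta_w=\pm\langle\mathbf DE_i^*\mathbf v,E_i^*\mathbf u\rangle$$

up to an error of mean absolute value $O(\eta^2)$.

Write $\mathbf u=\mathsf Ug$ and $\mathbf v=\mathsf Vg$, where $g$ is the vector of signs. The matrices $(\mathbf H-i\eta)\mathsf U$ and $(\mathbf H-i\eta)\mathsf V$ have norm $O(\eta)$, and $E_i^*GG^*E_i=S^2/\eta$. So $E_i^*\mathsf U$ and $E_i^*\mathsf V$ are both $\sqrt\eta\,S$ times a bounded matrix. As $S$ has size $O(r)$,

$$\mathbb E_g|\langle\mathbf DE_i^*\mathbf v,E_i^*\mathbf u\rangle|\lesssim\eta\|S\mathbf DS\|.$$

Invalid cells have probability $O(\eta_0)$. By Lemma 4.2 and Markov's inequality, the left side of (4.7) is therefore $\lesssim n^{2\alpha}U^{-1/3}$. Hence

$$\mathbb P(\mathcal B)\lesssim n^{6\alpha}U^{-1/3}=U^{-2/15}.$$

Summing over the $O(\log n)$ scales proves (4.6).

The last scale lies in $[1/n,2/n)$, where (4.6) says that $N(\eta)=0$. Thus $\|M^{-1}\|\le n$, and $N(\eta)\le n\eta$ for all $\eta\le\eta_0$. Splitting the singular values $s_j$ of $M$ at $\eta_0$,

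$$\sum_j\log(1+\eta_0^2/s_j^2)\le Cn\eta_0+C\eta_0\operatorname{Im}\operatorname{tr}G(\eta_0).$$

By (4.1), this is $O(n\eta_0)$ outside an event of probability $\lesssim\theta$. Hence $\log|\det M|=F_{\eta_0}+O(n\eta_0)$.

Both conclusions survive the removal of the truncation, with $2n$ in place of $n$. Finally, $F_{\eta_0}=n\Phi_{\eta_0}+O(n\eta_0)$ by Lemma 3.2, and $\Phi_{\eta_0}-\Phi=\int_0^{\eta_0}m\,d\eta=O(\eta_0)$ by Lemma 3.1. $\square$

## 5. Limiting resonance distribution

### 5.1. The edge law

**Theorem 5.1.** Let $0<\kappa<1/16$ and $\varepsilon=n^{-\kappa}$. For every $f\in C_c(\mathbb R\times(\mathbb R\setminus\mathcal E))$,

$$\frac1{n\varepsilon}\sum_{s}f\Big(\frac{\operatorname{Re}s-\delta/2}{\varepsilon},\operatorname{Im}s\Big)\longrightarrow\int_{\mathbb R}\int_{-\infty}^0f(x,t)\,\rho(t)\,dx\,dt$$

in probability. The sum is over the resonances of $X_n$, with multiplicity.

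*Proof.* We may assume that $f$ is smooth and supported in $\mathcal R=[-x_0,x_0]\times\mathcal I'$, where $\mathcal I'$ lies in the interior of an interval $\mathcal I$ as in Theorem 4.1. Put

$$u_n(x,t)=\frac{\log|Z_n(\delta/2+\varepsilon x+it)|}{n\varepsilon^2},\qquad u(x,t)=\pi\rho(t)x_-^2.$$

By Green's formula, the left side equals $\frac1{2\pi}\iint u_n(f_{xx}+\varepsilon^2f_{tt})$. Since $u_{xx}=2\pi\rho\,1_{\{x<0\}}$, it suffices to show that $u_n\to u$ in $L^1(\mathcal R)$, in probability.

We have $n^{7/8}=o(n\varepsilon^2)$. Theorem 4.1, applied with $\kappa/2$, and Lemma 3.1 show that $u_n\to u$ in measure, in probability. It remains to prove uniform integrability.

For every $y\ge0$ we have $\log y\le\log\frac{y+\eta^2}{1+\eta^2}+\eta^2|y-1|$. Therefore $\log|Z_n|\le F_{\eta_0}+Cn\eta_0^2$. By (3.1) and Lemmas 3.1 and 3.2, with probability tending to one,

$$\log|Z_n(s)|\le Cn(h_-^2+\eta_0)\qquad(\delta/2-c\le\sigma\le\delta+2,\ t\in\mathcal I).\tag{5.1}$$

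Fix $s_1=\delta+1+it_1$ with $t_1\in\mathcal I'$. Then

$$\log Z_n(s_1)=-\sum_w|w|^{-1}\operatorname{tr}K_w\cdot\#\{x:xw=x\}.$$

By Lemma A.1, a non-empty reduced word has $O(|w|^4)$ fixed points on average. So $\mathbb E|\log Z_n(s_1)|=O(1)$.

Apply the sub-mean inequality at $s_1$ in the rectangle $(\delta/2,\delta+2)+i\mathcal I$. Its harmonic measure dominates $c\,dt$ on compact subsets of the open left side. With (5.1), this gives

$$\int_{\mathcal I'}|u_n(0,t)|\,dt\le C\eta_0/\varepsilon^2\to0\tag{5.2}$$

with probability tending to one.

A non-positive subharmonic function on a disc has root mean square, on the concentric disc of half the radius, at most $C$ times its absolute value at the centre. Apply this to $\log|Z_n|-Cn\varepsilon^2$ on discs of radius $2(x_0+1)\varepsilon$ centred at $\delta/2+it$. The root mean square of $u_n$ on $[-x_0,x_0]\times[t-\varepsilon,t+\varepsilon]$ is then at most $C(1+|u_n(0,t)|)$. Use Cauchy–Schwarz on these boxes and average over $t\in\mathcal I'$. For every measurable $\mathcal R'\subset\mathcal R$ we get

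$$\int_{\mathcal R'}|u_n|\le C|\mathcal R'|^{1/2}+C\int_{\mathcal I'}|u_n(0,t)|\,dt.$$

With (5.2), this is the required uniform integrability. $\square$

### 5.2. The fractal Weyl exponent

**Theorem 5.2.** The set $\mathcal E$ has no accumulation point other than possibly $0$. There are $c,C,T_0>0$, depending only on $X$, such that for $T\ge T_0$,

$$cT^{-\delta}\le\frac1T\int_1^T\frac{dt}{\rho(t)}\le CT^{-\delta}.\tag{5.3}$$

For each $T\ge T_0$ and $0<\kappa<1/16$, with probability tending to one,

$$\#\{\text{resonances of }X_n:\ \delta/2-n^{-\kappa}\le\operatorname{Re}s\le\delta/2,\ 1\le\operatorname{Im}s\le T\}\ge c\,n^{1-\kappa}\,T^{1+\delta}.$$

*Proof.* Expanding (1.1) gives $B_z(t)=\sum_{j\ge0}z^j\int\cos(2tu)\,d\nu_j(u)$ with positive measures $\nu_j$. The measure $\nu_0$ comes from the first term, and $\nu_j$ from the pairs with $j(\xi,\xi')=j$ in the second. They are the images of the absolute values of the integrands under

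$$u=\log\frac{|\xi-\zeta||\xi'-\zeta'|}{|\xi-\zeta'||\xi'-\zeta|}\quad(j=0),\qquad u=\log\frac{|\xi-\zeta||\xi'-\zeta'|}{|\xi-\xi'||\zeta-\zeta'|}\quad(j\ge1).$$

We use four properties.

- The masses of the $\nu_j$ are uniformly bounded, by conformality and Lemma 2.1(2).
- For $j\ge j_0$, the measure $\nu_j$ is supported in $\{u\ge cj\}$.
- For $j<j_0$, an interval of length $l$ has $\nu_j$-measure at most $Cl^\delta$. Indeed, $u$ is piecewise monotone in $\xi$ with $|\partial_\xi u|\ge c$, so Lemma 2.1(6) applies.
- For small $l$ we have $\nu_0([-l,l])\ge cl^\delta$, from the configurations with $|\xi-\xi'|\le cl$.

Take an even $\psi\in C_c^\infty((-1,1))$ with $\psi\ge0$, $\hat\psi\ge0$ and $\psi(0)>0$. The four properties give, uniformly in $0<z<1$ and large $T$,

$$\int\psi(t/T)B_z(t)\,dt=T\sum_jz^j\int\hat\psi(2Tu)\,d\nu_j(u)\asymp T^{1-\delta}.$$

Let $\psi_0\in C_c^\infty((-1,1))$ equal $1$ near $0$. The Fourier transform of $\psi(t/T)\psi_0(t)$ is $O((1+|u|)^{-2})$ uniformly in $T\ge1$. So $\int\psi(t/T)\psi_0B_z\,dt=O(1)$. Subtract this and let $z\uparrow1$, using Lemma 2.3. We obtain

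$$\int\psi(t/T)(1-\psi_0(t))B(t)\,dt\asymp T^{1-\delta}.$$

Since $B$ is even and non-negative, (5.3) follows. In particular the analytic function $B$ does not vanish identically on $(0,\infty)$. This proves the claim about $\mathcal E$.

By Cauchy–Schwarz and (5.3),

$$\int_1^T\rho\ge(T-1)^2\Big/\int_1^T\rho^{-1}\ge cT^{1+\delta}.$$

Apply Theorem 5.1 to functions that approximate the indicator of $(-1,0)\times((1,T)\setminus\mathcal E)$ from below. This gives the last assertion. $\square$

## Appendix A. The polynomial method

The argument for the next lemma is that of [CGTV].

**Lemma A.1.** Let $Y$ be a fixed linear combination of the functions $1_{\{1w=1,\ 1w'=1\}}$, with $|w|,|w'|\le q$. Suppose that $|Y|\le1$ for every $n$ and $\phi$. Let $Y_\infty$ be its value on the Cayley tree. Then $|\mathbb EY-Y_\infty|\le Cq^4/n$.

*Proof.* Let $n\ge2q$. The probability that $w$ and $w'$ fix $1$ is a sum over the labelled graphs that the two loops can trace. A graph with $v$ vertices and $e_j$ edges of the $j$-th generator contributes $(n-1)_{v-1}/\prod_j(n)_{e_j}$, in falling factorials. Hence

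$$\mathbb EY=\frac{f(1/n)}{g(1/n)},\qquad g(y)=\prod_{i<2q}(1-iy)^d,$$

where $f$ is a polynomial of degree at most $Cq$ and $f(0)=Y_\infty$.

On $[0,y_0]$ with $y_0=c/q^2$, we have $1/2\le g\le1$ and $|g'|\le Cq^2$. Also $|f|\le1$ at the points $1/n$, whose gaps are $O(y_0^2)$. Markov's inequality for polynomials gives $\|f'\|_\infty\le Cq^2\|f\|_\infty/y_0$ on this interval. For small $c$, it follows that $\|f\|_\infty\le2$, and then $|(f/g)'|\le Cq^4$. If $1/n>y_0$, the claim is trivial. $\square$

*Proof of Lemma 3.2.* The operators $\mathbf H$ are uniformly bounded, and the blocks of $\mathbf H^2-I$ have bounded trace norm. The traces in (1) and (2) have the form $\operatorname{tr}((\mathbf H^2-I)g(\mathbf H))$. These functions $g$, and the function $(\lambda-i\eta_0)^{-1}$, are analytic and $O(\eta_0^{-1})$ within distance $\eta_0/2$ of a fixed interval containing the spectrum. They can therefore be approximated within $n^{-10}$ by polynomials of degree $q=\lceil\eta_0^{-1}\log^2n\rceil$.

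By exchangeability, the expected traces per vertex and the expectation in (3) now have the form covered by Lemma A.1, with $|Y|\le C\eta_0^{-2}$. The error is $O(q^4\eta_0^{-2}/n)=o(\eta_0)$.

Composing one generator with a transposition changes $L$ by $O(1)$ in trace norm, and so changes $F_{\eta_0}$ by $O(\eta_0^{-1})$. Azuma's inequality for random permutations gives

$$\mathbb P(|F_{\eta_0}-\mathbb EF_{\eta_0}|>n\eta_0)\le2e^{-cn\eta_0^4}=2e^{-c\sqrt n}.$$

Both $F_{\eta_0}$ and $n\Phi_{\eta_0}$ are $O(n/\eta_0)$-Lipschitz in $s$. A union bound over a net proves (1). $\square$

## Appendix B. Small sets of vertices

**Lemma B.1.** Fix $0<\alpha<1$. There is an event $\mathcal G$, invariant under relabelling, with $\mathbb P(\mathcal G)\ge1-n^{-\alpha/2}$, on which

$$\|(I-L_\Omega)^{-1}\|\le C\log^4n$$

for all $\Omega\subset[n]$ with $|\Omega|\le n^{1-\alpha}$, and all $s$ in a given compact set with $h\ge-1/\log n$.

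*Proof.* **Step 1: sparsity.** The expected number of sets of $l\le n^{1-\alpha}$ vertices that span at least $l+j$ edges is at most

$$\binom nl2^{dl}(l/n)^{l+j}\le(2^de)^ln^{-\alpha j}.$$

Take $j=\lfloor C_2l/\log n\rfloor+1$ with $C_2$ large, and sum over $l$. With the stated probability, every such set spans at most $l(1+C_2/\log n)$ edges. This is the event $\mathcal G$.

**Step 2: forests.** By Lemma 2.1(2), any set of at most $n$ reduced words satisfies $\sum\|K_w\|^2\le C\log n$. Indeed, each length up to $C\log n$ contributes $O(1)$, and each longer word contributes at most $1/n$.

Let $\mathcal F$ be a forest in the Schreier graph, and let $L_{\mathcal F}$ be the part of $L$ along its edges. The blocks of $\mathsf G=(I-L_{\mathcal F})^{-1}$ are the operators $K_w$ of its paths. We claim that the scalar matrix $(\|\mathsf G_{xy}\|)$ has norm at most $C\log^2n$. Its entries for paths through a given vertex are dominated by a rank-one matrix of norm $C\log n$. In each component, remove a vertex that leaves pieces of at most half the size. Repeating this $O(\log n)$ times proves the claim.

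**Step 3: cutting.** Starting from the graph induced on $\Omega$, repeat the following until nothing remains. First prune vertices of degree at most one for as long as possible. If a component is then a cycle, cut one of its edges. Otherwise cut the middle edge of a longest path whose interior vertices have degree two.

In the second case, suppose that $l$ vertices remain. There are at least $l$ edges. By Step 1 they form at most $3C_2l/\log n$ maximal paths of this kind. So each endpoint of the cut edge has an *arm* of length at least $c\log n$, which is pruned next. Different arms are edge-disjoint.

The uncut edges form a forest $\mathcal F$. If two vertices are both present at some time, the $\mathcal F$-path between them is also present at that time. Otherwise its first pruned vertex would have had degree at least two.

**Step 4: restoring the cut edges.** Write $L_\Omega=L_{\mathcal F}+\mathsf U\mathsf V$, through one copy of $\mathcal H$ for each directed cut edge $e$. If $e$ has label $a$, then $\mathsf V$ reads the $D_a$-component at the head of $e$, and $\mathsf U$ applies $K_a$ and writes at its tail. With $\mathsf W=\mathsf V\mathsf G\mathsf U$,

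$$(I-L_\Omega)^{-1}=\mathsf G+\mathsf G\mathsf U(I-\mathsf W)^{-1}\mathsf V\mathsf G.$$

It remains to bound $(I-\mathsf W)^{-1}$. The block of $\mathsf W$ between an edge and its reversal is zero. By Step 3, the other non-zero blocks are of two kinds.

The first kind consists of the diagonal blocks of edges cut from cycles. Each is a compression of some $K_w$, with $w$ cyclically reduced, to the component that $K_w$ reads. By Lemma 2.1(2), these operators have spectral radius less than one, and their norms tend to zero as $|w|\to\infty$. So this diagonal part $\mathsf W_0$ satisfies $\|(I-\mathsf W_0)^{-1}\|\le C$.

In every other block, the $\mathcal F$-path runs along a whole arm of whichever edge was cut first. The arm contributes a factor $O(n^{-c})$ by Lemma 2.1(2). At most $2d$ arms, and at most $2d$ cut edges, end at any vertex. So Step 2 gives $\|\mathsf W-\mathsf W_0\|\le Cn^{-c}\log^2n$. Hence $\|(I-\mathsf W)^{-1}\|\le C$, and the lemma follows. $\square$
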